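\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage,enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem*{known}{Theorem}
\newtheorem*{conjecture}{Conjecture}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\epsilon}
\newcommand{\sz}[1]{[\![#1]\!]}

\begin{document}

\title[Global solutions at the optimal threshold]{Global solutions at the optimal Sobolev threshold for cubic quasilinear dispersive systems in two and higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ifrim and Tataru conjectured that cubic quasilinear dispersive flows in dimension $n\ge2$ have global scattering solutions for small, non-localized data. For Schr\"odinger flows they proved this in $H^s$, $s>\frac{n+1}2$, with an extra structural condition when $n=2$.

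We show that the exponent $\frac{n+1}2$ is universal. We consider analytic cubic quasilinear systems of any order $\kappa>1$, with nondegenerate dispersion of any signature and transversal three wave interactions. We prove (i) global well-posedness, scattering and asymptotic completeness for small $H^s$ data, $s>\frac{n+1}2$, assuming only that the nonlinearity is hyperbolic, and (ii) that this range is optimal for every scalar dispersion relation. We also obtain (iii) a global result for degenerate dispersion relations, whose only dispersive input is a linear $L^4_{t,x}$ bound.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study small solutions of cubic quasilinear dispersive equations in $\R^n$, $n\ge2$, when the data have no decay beyond that given by a Sobolev norm. For Schr\"odinger flows, Ifrim and Tataru \cite{IT} discovered that the global dynamics can be controlled only half a derivative above scaling. Their proof rests on the mass and momentum identities of a second order differential operator. We show that the phenomenon is much more general. There are three goals:
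\begin{enumerate}[label=\roman*)]
\item to prove global well-posedness and scattering in $H^s$, $s>\frac{n+1}2$, for systems of arbitrary order $\kappa>1$, local or nonlocal, with no conservation structure;
\item to prove that this threshold is the right one, whatever the order and the dispersion relation;
\item to reduce the nonlinear problem, also for degenerate dispersion relations, to one estimate for the constant coefficient flow.
\end{enumerate}

\subsection{The global well-posedness conjecture}
The following was proposed in \cite{IT}, after the one dimensional work \cite{IT1,IT3}.

\begin{conjecture}[Ifrim--Tataru]
In dimension $n\ge2$, a translation invariant quasilinear dispersive flow with cubic nonlinearity has global solutions, which scatter, whenever the data are small.
\end{conjecture}

The model case is
\begin{equation}\label{qnls}
i\partial_tu+g^{jk}(u)\partial_j\partial_ku=F(u,\partial u),
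\end{equation}
where $g$ is real, $g(0)$ is nondegenerate, $g-g(0)$ is quadratic, and $F$ is cubic and at most quadratic in $\partial u$. The local theory goes back to Kenig--Ponce--Vega \cite{KPV} and, for non-localized data, to Marzuola--Metcalfe--Tataru \cite{MMT}. The global result is due to \cite{IT} for definite metrics and to Ifrim--Pineau--Tataru \cite{IPT1} for indefinite ones.

\begin{known}[\cite{IT,IPT1}]
Small $H^s$ data for \eqref{qnls} yield global scattering solutions if $n\ge3$ and $s>\frac{n+1}2$, or if $n=2$ and $s\ge2$, or if $n=2$, $s>\frac32$ and the cubic symbol is real on the diagonal (the conservative condition).
\end{known}

For definite metrics, the second range is quoted as $s\ge\frac74$ in \cite{IPT2}. That paper proves low regularity global well-posedness for deep gravity water waves, where the dispersion has order $\frac12$. For the skew mean curvature flow, the geometric structure gives global results at critical regularity when $n\ge3$, see \cite{SZZ} and its references. General dispersion relations were considered in \cite{IT4}, for semilinear equations in one dimension.

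\subsection{Quasilinear dispersive flows: the set-up}
We consider
\begin{equation}\tag{QD}\label{qd}
i\partial_tu=\omega(D)u+N(u),\qquad u(0)=u_0,\qquad u:\R\times\R^n\to\R^p,
\end{equation}
where $i\omega(D)$ and $iN$ preserve real functions. Complex equations are included by separating real and imaginary parts. The order $\kappa>1$ is any real number.

Let $u_\lambda=P_\lambda u$, $\lambda\in\{1,2,4,\dots\}$, be the Littlewood--Paley pieces of $u$, and let $S^m$ be the usual class of multipliers of order $m$. An \emph{analytic symbol of order $m$} is a function $a(U,\xi)$ which is bounded and holomorphic in $U$ near $0$, with values in $S^m$. It is \emph{quadratic} if it vanishes to second order at $U=0$. A \emph{form} is an operator
\[
L(f_1,\dots,f_k)(x)=\int \mathsf K(dy)\,[f_1(x-y_1),\dots,f_k(x-y_k)],
\]
where $\mathsf K$ is a finite tensor valued measure. Its total variation is denoted by $\|L\|$. A \emph{remainder} is a series
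\begin{equation}\label{rem}
R(u)=\sum_{k\ge3}\sum_{\lambda_1,\dots,\lambda_k}L_{\vec\lambda}(u_{\lambda_1},\dots,u_{\lambda_k}),\qquad
\|L_{\vec\lambda}\|\le C_\delta^k\,\lambda_{(1)}^{\kappa-1}\lambda_{(2)}^{1+\delta}\quad\text{for all }\delta>0,
\end{equation}
where $\lambda_{(1)}\ge\lambda_{(2)}$ are the two largest input frequencies.

\begin{definition}\label{d:N}
$N$ is \emph{cubic and quasilinear of order $\kappa$} if
\[
N(u)=\sum_\lambda b(Mu_{\le\lambda},D)u_\lambda+R(u),
\]
where $M\in S^0$ is a multiplier preserving real functions, $b$ is a quadratic analytic symbol of order $\kappa$ with $b(U,-\xi)=-\overline{b(U,\xi)}$, and $R$ is a remainder.
\end{definition}

This includes all analytic cubic terms which are polynomial in the derivatives of $u$ and carry at most $\kappa$ derivatives in total, see Lemma~\ref{l:mono}. Solutions always take values in a small ball of $B^0_{\infty,1}$, so that the sums over $k$ converge. Our hypotheses are as follows.

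\begin{enumerate}[label=(H\arabic*)]
\item \emph{Dispersion of order $\kappa$.} The matrix $\omega(\xi)$ is Hermitian, and smooth for $\xi\ne0$. The kernel of $\omega(D)P_1$ is $O(\la x\ra^{-n-1-\alpha})$ for some $\alpha\in(0,1]$. For large $\xi$ we have $\omega=\sum_j\omega_j\Pi_j$, where the $\Pi_j\in S^0$ are orthogonal projections with sum $I$, the $\omega_j\in S^\kappa$ are real, and $|\nabla\omega_j|\gtrsim|\xi|^{\kappa-1}$.

\item \emph{The linear $L^4$ bound.} For some $\gamma\ge\frac{n-\kappa}4$,
\[
\|e^{-it\omega(D)}P_\lambda f\|_{L^4(\R\times\R^n)}\lesssim\lambda^\gamma\|f\|_{L^2}.
\]

\item \emph{Hyperbolicity.} There are quadratic analytic symbols $\ell-I$ of order $0$ and $h$ of order $\kappa$, with $\ell(U,-\xi)=\overline{\ell(U,\xi)}$ and $h(U,-\xi)=-\overline{h(U,\xi)}$, such that for large $\xi$ and real $U$ the matrix $h$ is Hermitian and commutes with each $\Pi_j$, and
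\[
\ell\,(\omega+b)=(\omega+h)\,\ell\quad\text{modulo analytic symbols of order }\kappa-1.
\]

\item \emph{Three wave transversality.} For each $\varrho\in(0,1)$ there is $c>0$ such that, if $\lambda$ is large, $\varrho\lambda\le|\xi^i|\le\lambda$ and $\pm\xi^1\pm\xi^2\pm\xi^3=0$, then for all $j_1,j_2,j_3$ two of the three velocities $\nabla\omega_{j_i}(\xi^i)$ differ by at least $c\lambda^{\kappa-1}$.
\end{enumerate}

The only condition on the nonlinearity is (H3), which generalizes the requirement that $g$ be real in \eqref{qnls}. Some bound as in (H2) is unavoidable. Indeed, for $N=|u|^2u$, pairing the first Picard iterate with the data gives the fourth power of the $L^4$ norm of the free wave.

We call the dispersion \emph{nondegenerate} if (H2) holds with the scaling exponent $\gamma=\frac{n-\kappa}4$. For large $\lambda$, it suffices that the Hessians of $\lambda^{-\kappa}\omega_j(\lambda\,\cdot)$ have two eigenvalues, of any sign, bounded away from zero on the unit annulus. Stationary phase then bounds the kernel by $\lambda^{n-\kappa}|t|^{-1}$, and the $TT^*$ argument applies. Bounded frequencies are treated in the same way if the branches of $\omega$ are smooth with Hessians of rank at least two. If instead they are homogeneous of degree at most $n$, with this rank away from $0$, one uses scaling and the Littlewood--Paley inequality.

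\subsection{Quasilinear dispersive flows: global solutions}
We call a solution \emph{regular} if it is continuous in time with values in $H^{\sigma_0+\kappa+1}$, where $\sigma_0=s+\kappa+3|\gamma|+4$. As in \cite{IT}, rough solutions are the unique limits of regular ones. Our main result is the following.

\begin{theorem}\label{t:main}
Let $n\ge2$ and $\kappa>1$. Let $N$ be cubic and quasilinear of order $\kappa$, and assume (H1)--(H4) with $\gamma=\frac{n-\kappa}4$. If $s>\frac{n+1}2$, then there is a ball $\mathcal B$ centered at $0$ in $H^s$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item Each $u_0\in\mathcal B\cap H^\infty$ generates a unique global regular solution. The map $u_0\mapsto u$ extends to a continuous map $\mathcal B\to C_b(\R;H^s)$, and
\[
\|u\|_{L^\infty_tH^s}\lesssim\|u_0\|_{H^s},\qquad\|u-u'\|_{L^\infty_tL^2}\lesssim\|u_0-u_0'\|_{L^2}.
\]
\item The limits $u_\pm=\lim_{t\to\pm\infty}e^{it\omega(D)}u(t)$ exist in $H^s$.
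\item The maps $u_0\mapsto u_\pm$ are bi-Lipschitz for the $L^2$ distance. They are $H^s$ homeomorphisms onto their images, which contain a neighborhood of $0$ in $H^s$.
\end{enumerate}
\end{theorem}

Without nondegeneracy or transversality, only the exponent changes.

\begin{theorem}\label{t:gen}
Assume (H1)--(H3), with any $\gamma$. Then the conclusions of Theorem~\ref{t:main} hold for $s>s_*$, where
\[
s_*=2\gamma+\tfrac{\kappa+1}2\quad\text{if (H4) holds},\qquad s_*=2\gamma+\tfrac{\kappa+2}2\quad\text{otherwise}.
\]
\end{theorem}

Theorem~\ref{t:main} is a special case of Theorem~\ref{t:gen}. Its range of exponents cannot be enlarged, even for short times.

\begin{theorem}\label{t:ill}
Let $n\ge2$, and let $\omega$ be a real scalar symbol satisfying (H1). There is a cubic quasilinear nonlinearity of order $\kappa$, satisfying (H3), for which the complex scalar equation \eqref{qd} has the following property. If $\frac n2<s\le\frac{n+1}2$ and $\eps,T,K>0$, then there is a Schwartz datum with $\|u_0\|_{H^s}\le\eps$ which admits no solution on $[0,T]$ with $\|u\|_{L^\infty_tH^s}\le K$.
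\end{theorem}

We do not treat orders $\kappa\le1$ or non-analytic coefficients. We also do not claim that $s_*$ is optimal outside the setting of Theorem~\ref{t:main}.

\subsection{Examples}
Condition (H3) holds with $\ell=I$ if $b$ is Hermitian and commutes with the $\Pi_j$. It also holds if $|\omega_j-\omega_k|\gtrsim|\xi|^\kappa$ for $j\neq k$, and $\omega+b$ has real semisimple eigenvalues $a_j(U,\xi)$ with the same multiplicities as the $\omega_j$. In that case, if $\Pi_j(U,\xi)$ are the Riesz projections of $\omega+b$, one takes
\[
\ell=\sum_j\Pi_j(\xi)\Pi_j(U,\xi),\qquad h=\sum_j(a_j-\omega_j)\Pi_j(\xi).
\]
Condition (H4) holds for a complex scalar equation if $\omega$ has an even homogeneous principal part with injective gradient. Indeed, equal velocities then force $\xi^i=\pm\xi^1$, and three such vectors cannot add up to zero. Thus Theorem~\ref{t:main} covers:
\begin{enumerate}[label=(\roman*)]
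\item Quasilinear flows with dispersion $|\xi|^\kappa$, $1<\kappa\le n$, and fourth order flows with dispersion $|\xi|^4+|\xi|^2$ in all dimensions $n\ge2$.
\item Equations with top order terms in $\bar u$, such as the superfluid film equation $i\partial_tu+\Delta u+u\Delta|u|^2=0$. Here $a_\pm=\pm|\xi|^2\sqrt{1+2|u|^2}$.
\item Hyperbolic Schr\"odinger systems with masses $m_j>0$, provided $m_i\ne m_j+m_k$ for all $i,j,k$.
\item The equation \eqref{qnls} with analytic coefficients, in any signature and without the conservative condition.
\end{enumerate}
Theorem~\ref{t:gen} applies for $s>\frac52$ to real cubic third order perturbations of the flow $\partial_tu+\partial_1\Delta u=0$ in $\R^3$, where (H4) fails. Hyperbolic fully nonlinear equations, with $N=F(u,\dots,\partial^\kappa u)$, are covered by taking $\la D\ra^\kappa u$ as the unknown.

\subsection{Outline of the paper}
The bootstrap on frequency envelopes and bilinear bounds follows the scheme of \cite{IT}, as does the idea of measuring sources by their products with solutions. The steps are the following.

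\textbf{I. The paradifferential flow.} In Section~\ref{s:para} we symmetrize the system and localize it to small frequency balls, on which the group velocity is nearly constant.

\textbf{II. Interaction Morawetz bounds.} In Section~\ref{s:im} we integrate the mass density over hyperplanes and use a one dimensional interaction functional. This device comes from Planchon--Vega \cite{PV} and \cite{IT1}, and is close to the div-curl lemma of Zhou and collaborators \cite{SZ,HTZ}. We use no momentum identity. The mass flux is bounded from the size of a self-adjoint kernel, so no derivative falls on the coefficients and the form of $\omega$ plays no role.

\textbf{III. Strichartz estimates.} Section~\ref{s:str} contains the key step. Estimates with loss are usually obtained by cutting time into short intervals \cite{BC,BGT}. We instead cut space-time along the level sets of an escape function in the spirit of Doi \cite{Doi}, built from the low frequency mass. This gives about $\lambda$ slabs. A wave of frequency $\lambda$ crosses each of them once, and behaves like a free wave inside it. The resulting global $L^4$ bound loses $\frac14$ derivative, compared with $\frac12$ in the variable coefficient Strichartz estimate of \cite{IT}. This is what the threshold $\frac{n+1}2$ requires.

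\textbf{IV. Rough solutions and optimality.} Theorem~\ref{t:gen} is proved in Section~\ref{s:gwp}. Theorem~\ref{t:ill} is proved in Section~\ref{s:ill}, using the amplification mechanism behind Mizohata's condition \cite{Miz}.

\section{Notations and preliminaries}

Fix $s>s_*$ and set $\delta=\frac14\min\{s-s_*,1\}$. Note that $s_*\ge\frac{n+1}2$. The symbol of $P_{\le\lambda}$ is $\psi(\xi/\lambda)$, where $\psi$ is smooth and radial, equal to $1$ for $|\xi|\le1$, and supported in $|\xi|\le2$. The multiplier $\tilde P_\lambda$ equals $1$ on $\frac\lambda4\le|\xi|\le4\lambda$ and is supported in $\frac\lambda8\le|\xi|\le8\lambda$. In a $k$-linear term, powers of $k$ are absorbed into $C^k$. We use the following result.

\begin{lemma}[Christ--Kiselev \cite{CK}]\label{l:ck}
Let $X,Y$ be Banach spaces and $1\le q_1<q_2\le\infty$. If $f\mapsto\int G(t,t')f(t')\,dt'$, with $G$ a locally integrable operator valued kernel, is bounded from $L^{q_1}(\R;X)$ to $L^{q_2}(\R;Y)$, then so is $f\mapsto\int_{t'<t}G(t,t')f(t')\,dt'$, with comparable norm.
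\end{lemma}

\subsection{Symbol calculus}

\begin{lemma}\label{l:calc}
Let $a,a'$ be analytic symbols of orders $m,m'$, supported in $|\xi|\approx\lambda$, whose $U$-dependent parts are quadratic. Let $U=Mu_{\le\mu}$ with $\mu\le\lambda$. Then
\[
a(U,D)a'(U,D)f-(aa')(U,D)f
\]
is a sum of forms $L(u_{\mu_1},\dots,u_{\mu_k},f)$, with $k\ge2$, $\mu_i\le\mu$ and $\|L\|\le C^k\lambda^{m+m'-1}\max_i\mu_i$. The same holds for $a(U,D)^*f-a^*(U,D)f$, with $m'=0$.
\end{lemma}

\begin{proof}
We have $a(U,D)f(x)=\int\check a(U(x),y)f(x-y)\,dy$. By Cauchy's estimates, the $k$-linear Taylor term of $\check a$ has $L^1_y$ norm at most $C^k\lambda^m$ and first moment at most $C^k\lambda^{m-1}$. Each difference in the lemma arises from replacing $U(x-y)$ by $U(x)$ in one kernel. After telescoping, one factor is $Mu_{\mu_i}(x-y)-Mu_{\mu_i}(x)$. This is a linear form in $u_{\mu_i}$ of norm $O(\mu_i|y|)$.
\end{proof}

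\begin{lemma}\label{l:mono}
Let $A_i\in S^{m_i}$, with $m_i\in\{0\}\cup[1,\kappa]$ and $\sum_{i=0}^lm_i\le\kappa$. Let $F$ be analytic near $0$. If $N(u)=A_0[F(Mu)A_1u\cdots A_lu]$ vanishes to third order and $iN$ is real, then $N$ is as in Definition~\ref{d:N}.
\end{lemma}

\begin{proof}
Expand in Taylor series and in dyadic pieces. Terms with $\lambda_{(2)}\gtrsim\lambda_{(1)}/k$ have norm at most $C^k\lambda_{(1)}^\kappa\log(2\lambda_{(1)})$, so they are remainders. In the other terms the output has frequency $\approx\lambda_{(1)}$. Let $m$ be the order of the multiplier on the highest factor. If $m_0+m\le\kappa-1$, then \eqref{rem} holds. Otherwise all other multipliers have order zero, and we include them in $M$. Commuting $A_0$ onto the highest factor costs a remainder, and what is left is the sum in Definition~\ref{d:N}.
\end{proof}

Changing $b$ by a quadratic analytic symbol of order $\kappa-1$ changes $N$ by a remainder. We may therefore cut off $\ell-I$ and $h$ at low frequency, and assume that for all $\xi$
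\begin{equation}\label{exact}
\ell\,(\omega+b)=(\omega+h)\,\ell.
\end{equation}

\subsection{Sectors}
Fix a dyadic $\lambda_0$ such that the statements for large $\xi$ in (H1) and (H3) hold when $|\xi|\ge\lambda_0/8$. Let $\eta$ be small.

For $\lambda\ge\lambda_0$, cover the support of $P_\lambda$ by $O(\eta^{-n})$ balls $B$ of radius $\eta\lambda$, with a smooth partition of unity $p_B$. A \emph{sector} is a pair $\theta=(B,j)$. We set
\[
P_\theta=p_B(D)\Pi_j(D)P_\lambda,\qquad V_\theta=\nabla\omega_j(\text{center of }B),\qquad A_\theta=C_0\eta\lambda^{\kappa-1}.
\]
Let $k_\theta$ be the probability density on $\R$ proportional to $\la\eta\lambda z\ra^{-8}$. Let $\cH_\theta$ be the space of $L^2$ functions with Fourier support in $2B$ which lie in the range of $\Pi_j(D)$.

For $\lambda<\lambda_0$ there is a single sector. For it we set $P_\theta=P_\lambda$, $\Pi_j=I$, $\omega_j=\omega$, $V_\theta=0$, $A_\theta=C_0$, and take $k_\theta$ proportional to $\la z\ra^{-1-\alpha}$. Here $2B$ means the support of $P_\lambda$, and $3B$ a slightly larger set.

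The constant $C_0$ comes from Lemma~\ref{l:flux} and is independent of $\eta$. Since $\kappa>1$, there is $c_0\le1/\lambda_0$, independent of $\eta$, such that for small $\eta$ and sectors $\theta,\theta'$ at frequencies $\lambda$ and $\mu\le c_0\lambda$,
\begin{equation}\label{sep}
|V_\theta-V_{\theta'}|\approx\lambda^{\kappa-1},\qquad|V_\theta-V_{\theta'}|\ge2(A_\theta+A_{\theta'}).
\end{equation}
After $c_0$ we choose, in this order, $\eta$ and $c_2$, then a dyadic $c_1\le\min\{\eta,1/(64\lambda_0)\}$, and finally the size of the data. Implicit constants may depend on $\eta,c_1,c_2$, unless they are called \emph{absolute}. They never depend on the length of the time interval.

We write $\cK(y)=(\eta\lambda)^n\la\eta\lambda y\ra^{-N_0}$, where $N_0$ is large and may decrease from line to line.

\section{A frequency envelope formulation of the results}

We use frequency envelopes in the sense of Tao \cite{Tao}. A positive sequence $d_\lambda$ is a \emph{$\sigma$-envelope} if
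\[
(\lambda/\lambda')^\sigma d_\lambda\le d_{\lambda'}\le(\lambda'/\lambda)^\delta d_\lambda,\qquad\lambda\le\lambda'.
\]
It is an envelope \emph{for} $f$ if $\|f_\lambda\|_{L^2}\le d_\lambda$. For $f\neq 0$, the minimal one is
\[
d_\lambda[f]=\sup_\mu\min\{(\mu/\lambda)^\sigma,(\lambda/\mu)^\delta\}\|f_\mu\|_{L^2}.
\]
If $\sigma>s$, then $\|\lambda^sd_\lambda[f]\|_{\ell^2}\lesssim\|f\|_{H^s}$, and the tails of this sum are uniformly small on compact subsets of $H^s$. If $\sigma=\delta$, then $\|d_\lambda[f]\|_{\ell^2}\lesssim\|f\|_{L^2}$.

\begin{theorem}\label{t:fe}
Assume the hypotheses of Theorem~\ref{t:gen}. Let $\sigma\ge s$, and let $\eps$ be small depending on $\sigma$. Let $u,u'\in C([0,T];H^{\sigma+\kappa+1})$ be solutions whose data have $H^s$ norm at most $\eps$.
\begin{enumerate}[label=(\alph*)]
\item For every $\sigma$-envelope $d_\lambda$ for $u_0$,
\begin{equation}\label{fe}
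\|u_\lambda\|_{L^\infty_tL^2_x}+\lambda^{-\gamma-\frac14}\|u_\lambda\|_{L^4_{t,x}}\lesssim d_\lambda.
\end{equation}
\item $\|u-u'\|_{L^\infty_tL^2_x}\lesssim\|u_0-u_0'\|_{L^2}$.
\end{enumerate}
The constants depend on the equation only through the bounds in Definition~\ref{d:N} and in (H1)--(H4).
\end{theorem}

We prove this by a continuity argument, with $\eps_1=C_1\eps$ and $C_1$ large. The first bootstrap assumption is
\begin{equation}\label{boot1}
\|u_\lambda\|_{L^\infty_tL^2_x}\le\eps_1\lambda^{-s}.
\end{equation}
It implies $\sum_\lambda\|u_\lambda\|_{L^\infty}\lesssim\eps_1$. The second assumption is \eqref{boot2} below.

\section{A paradifferential expansion of the equation}\label{s:para}

Let $u$ be as in Theorem~\ref{t:fe}, and assume \eqref{boot1}. Set
\[
U_\lambda=Mu_{\le c_1\lambda},\qquad\ell_\lambda=I+(\ell-I)(U_\lambda,D)\tilde P_\lambda,\qquad v_\theta=P_\theta\ell_\lambda u,\qquad v_\lambda=P_\lambda\ell_\lambda u .
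\]
If $c_1\lambda<1$, then $U_\lambda=0$. The function $v_\lambda$ is real, and it is the sum of the $v_\theta$ at frequency $\lambda$. For $X=L^2_x$, $L^\infty_tL^2_x$ or $L^4_{t,x}$ we have
\begin{equation}\label{uv}
\|u_\lambda-v_\lambda\|_X\lesssim\eps_1^2\sum_{\lambda/16\le\lambda'\le16\lambda}\|u_{\lambda'}\|_X.
\end{equation}
Let $\chi_\theta$ be a smooth cutoff, equal to $1$ on $B$ and supported in $2B$. For an operator $G$ we write $\operatorname{Sym}G=\frac12(G+G^*)$.

\begin{proposition}\label{p:para}
The functions $v_\theta$ take values in $\cH_\theta$, and solve
\begin{equation}\label{para}
i\partial_tv_\theta=(\omega_j(D)+H_\theta)v_\theta+f_\theta .
\end{equation}
Here $f_\theta$ takes values in $\cH_\theta$ and is a remainder in the variables $v_\mu$, uniformly in $\theta$. We have $H_\theta=0$ if $c_1\lambda<1$. Otherwise
\[
H_\theta=\operatorname{Sym}\big[\chi_\theta(D)\Pi_j(D)\,h(\tilde U_\lambda,D)\,\Pi_j(D)\chi_\theta(D)\big],
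\]
where $\tilde U_\lambda$ is real and has the form
\begin{equation}\label{tU}
\tilde U_\lambda=\sum_{k\ge1}\sum_{\mu_1,\dots,\mu_k\le c_1\lambda}L_{\vec\mu}(v_{\mu_1},\dots,v_{\mu_k}),\qquad\|L_{\vec\mu}\|\le C^k.
\end{equation}
All these forms are independent of the solution.
\end{proposition}

\begin{proof}
\emph{Step 1: the equation in terms of $u$.} We write $\equiv$ for equality modulo remainders in $u$, and set $U=U_\lambda$.

Consider a $k$-linear term in $b(Mu_{\le\lambda'},D)u_{\lambda'}$ whose output has frequency $\approx\lambda$. If $\lambda'/\lambda\notin[\frac1{64},64]$, then one of its coefficient frequencies is $\gtrsim\lambda'/k$, so the term is a remainder. If $\lambda'\approx\lambda$, it is still a remainder when some coefficient frequency exceeds $c_1\lambda$. This settles the case $c_1\lambda<1$, where $P_\lambda N(u)\equiv0$. For larger $\lambda$, Lemma~\ref{l:calc} gives
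\[
\tilde P_\lambda\, i\partial_tu\equiv\big(\tilde p_\lambda(\omega+b)\big)(U,D)u ,
\]
where $\tilde p_\lambda$ is the symbol of $\tilde P_\lambda$. The symbol $p_\theta$ of $P_\theta$ commutes with $\omega+h$. Hence Lemma~\ref{l:calc} and \eqref{exact} yield
\[
P_\theta\ell_\lambda\,i\partial_tu\equiv\big(p_\theta\ell(\omega+b)\big)(U,D)u=\big((\omega+h)p_\theta\ell\big)(U,D)u\equiv(\omega_j(D)+H^0_\theta)v_\theta .
\]
Here $H^0_\theta$ is defined as $H_\theta$, but with $U$ in place of $\tilde U_\lambda$. The last step uses that $h$ is Hermitian.

Next we show that $P_\theta(\partial_t\ell_\lambda)u\equiv0$. This expression has one input at frequency $\approx\lambda$, at least one factor $U$, and the factor
\[
\partial_tU=-i\sum_{\mu\le c_1\lambda}MP_\mu(\omega(D)u+N(u)).
\]
The linear part contributes the weight $\mu^\kappa\le\lambda^{\kappa-1}\mu$. A $k$-linear term of $N$ with highest input frequency $\nu$ contributes at most $C^k\nu^{\kappa+\delta'}$, for any $\delta'>0$, including the logarithm from the sum over $\mu$. If $\nu\le\lambda$, this is bounded by $C^k\lambda^{\kappa-1}\nu^{1+\delta'}$. If $\nu>\lambda$, the output frequency is much smaller than $\nu$, so a second input frequency is $\gtrsim\nu/k$. In both cases \eqref{rem} holds.

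\emph{Step 2: inversion.} We iterate the identity
\[
u_\lambda=v_\lambda-P_\lambda(\ell-I)(U_\lambda,D)\tilde P_\lambda u .
\]
By \eqref{boot1}, the iteration converges absolutely in the norm $\sum_\lambda\|\cdot\|_{L^\infty}$. The result is a sum of real forms in the $v_\mu$, indexed by trees whose internal vertices have at least three children.

There are at most $C^k$ such trees with $k$ leaves. The frequency of an internal vertex is within a factor $16$ of that of its last child. So the leaf frequencies determine all other frequencies up to $C^k$ choices. The $k$-linear forms therefore have norm at most $C^k$, and each has a distinguished input with frequency in $[16^{-k}\lambda,16^k\lambda]$. Consequently, substituting this expansion into a remainder in $u$ produces a remainder in $v$.

Finally, expand $U_\lambda$ in the same way, and let $\tilde U_\lambda$ be the sum of the terms in which all input frequencies are at most $c_1\lambda$. Each term of $(H^0_\theta-H_\theta)v_\theta$ has norm at most $C^k\lambda^\kappa$ and has two inputs at frequency $\gtrsim\lambda$. So it is a remainder. That $f_\theta\in\cH_\theta$ follows from \eqref{para}.
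\end{proof}

Since $h$ is quadratic, the kernel of $H_\theta$ satisfies
\begin{equation}\label{Hker}
|H_\theta(t;x,x')|\lesssim\lambda^\kappa\int\cK(x-y)|\tilde U_\lambda(t,y)|^2\cK(y-x')\,dy\lesssim\eps_1^2\lambda^\kappa\cK(x-x').
\end{equation}

\section{Density-flux relations and interaction Morawetz bounds}\label{s:im}

\subsection{Density-flux relations}
For a unit vector $e$, the marginal mass density of a function $w$ is $\rho(t,z)=\int_{x\cdot e=z}|w(t,x)|^2$.

\begin{definition}\label{d:wave}
A function $w\in C([0,T];L^2)$ with Fourier support in $3B$ is a \emph{$\theta$-wave of size at most $d$} if:
\begin{enumerate}[label=(\roman*)]
\item $\|w\|_{L^\infty_tL^2_x}\le d$ and $\|w\|_{L^4_{t,x}}\le\lambda^{\gamma+\frac14}d$;
\item for every unit vector $e$,
\begin{equation}\label{df}
\partial_t\rho+\partial_z\big((V_\theta\cdot e)\rho+r\big)=\varsigma,\qquad|r|\le A_\theta\,k_\theta*\rho,
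\end{equation}
with $\|\varsigma\|_{L^1_{t,z}}\le d^2$.
\end{enumerate}
\end{definition}

Spatial translates of a wave are waves of the same size.

\begin{lemma}\label{l:flux}
Assume \eqref{boot1}. Let $w$ have Fourier support in $3B$ and lie in the range of $\Pi_j(D)$. Suppose that
\begin{equation}\label{lin}
i\partial_tw=(\omega_j(D)+H)w+f,\qquad f\in L^1_tL^2_x,
\end{equation}
where $H=H_\theta$ or $H=0$. Then \eqref{df} holds, with $\|\varsigma\|_{L^1}\le2\iint|f||w|$. In particular, $w$ is a $\theta$-wave of size at most
\[
\sz w:=\max\Big\{\|w\|_{L^\infty_tL^2_x},\ \lambda^{-\gamma-\frac14}\|w\|_{L^4_{t,x}},\ \Big(2\iint|f||w|\Big)^{\frac12}\Big\}.
\]
\end{lemma}

\begin{proof}
Let $\lambda\ge\lambda_0$. On $3B$ we write
\begin{equation}\label{aff}
\omega_j(\xi)=c+V_\theta\cdot\xi+E_0(\xi),
\end{equation}
where $E_0$ is the Taylor remainder at the center of $B$, smoothly cut off to $4B$. The kernel of $E_0(D)$ is bounded by an absolute constant times $\eta^2\lambda^\kappa\cK$. By \eqref{Hker}, for small $\eps_1$ the same is true for the self-adjoint operator $E=E_0(D)+H$. We have
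\[
(\partial_t+V_\theta\cdot\nabla)|w|^2=2\Im(\bar w\cdot Ew)+2\Im(\bar w\cdot f).
\]
This gives the identity in \eqref{df}, with $r(z)=2\Im\int_{x\cdot e>z}\bar w\cdot Ew\,dx$. By self-adjointness, the part of the kernel with both variables in the half-space does not contribute. So
\[
r(z)=2\Im\iint_{x\cdot e>z>x'\cdot e}\bar w(x)\cdot E(x,x')w(x')\,dx\,dx' .
\]
Hence, if $|E(x,x')|\le G(x-x')$, then
\[
|r|\le G_e*\rho,\qquad G_e(\zeta)=\int_{y\cdot e>|\zeta|}G(y)\,dy .
\]
For $G=C\eta^2\lambda^\kappa\cK$ we get $G_e\le C_0\eta\lambda^{\kappa-1}k_\theta$, with $C_0$ absolute. For $\lambda<\lambda_0$ we take $E=\omega(D)P_{\le2\lambda_0}$, and by (H1) we may use $G=C\la y\ra^{-n-1-\alpha}$.
\end{proof}

Our second bootstrap assumption is
\begin{equation}\label{boot2}
\sz{v_\theta}\le\eps_1\lambda^{-s}\qquad\text{for all sectors }\theta.
\end{equation}

\subsection{The bilinear estimate}

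\begin{lemma}\label{l:bi}
Let $w,w'$ be waves of sizes $d,d'$, in sectors $\theta,\theta'$ at frequencies $\lambda\ge\mu$. If $|V_\theta-V_{\theta'}|\ge2(A_\theta+A_{\theta'})$, then
\[
\big\||w||w'|\big\|_{L^2_{t,x}}\lesssim\mu^{\frac{n-1}2}|V_\theta-V_{\theta'}|^{-\frac12}dd' .
\]
\end{lemma}

\begin{proof}
Let $e$ be the direction of $V_\theta-V_{\theta'}$, and set
\[
I_y(t)=\iint_{z-y>z'}\rho(t,z)\rho'(t,z')\,dz\,dz',\qquad J(y)=\int_0^T\!\!\int\rho(t,z)\rho'(t,z-y)\,dz\,dt .
\]
By Bernstein's inequality, $J^*=\sup_yJ(y)$ is finite. By \eqref{df},
\[
\frac{dI_y}{dt}=\int\Big(|V_\theta-V_{\theta'}|\rho(z)\rho'(z-y)+r(z)\rho'(z-y)-\rho(z)r'(z-y)\Big)dz
\]
plus two source terms, each of $L^1_t$ norm at most $(dd')^2$. Also $0\le I_y\le(dd')^2$. Since $k_\theta$ and $k_{\theta'}$ are probability densities, integration in time gives
\[
|V_\theta-V_{\theta'}|J(y)\le(A_\theta+A_{\theta'})J^*+3(dd')^2.
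\]
We take the supremum in $y$ and absorb the first term on the right. To conclude, Bernstein's inequality on the hyperplane gives $\sup_{x\cdot e=z}|w'|^2\lesssim\mu^{n-1}\rho'(z)$.
\end{proof}

\subsection{The perturbative terms}
For a source term $f$ we define
\[
\cN_\theta(f)=\sup\int_0^T\!\!\int|f||w|\,dx\,dt .
\]
The supremum is over all finite sums $w=\sum_m1_{I_m}w_m$, where the $I_m$ are disjoint time intervals and the $w_m$ are $\theta$-waves whose squared sizes add up to at most $1$.

\begin{lemma}\label{l:multi}
Let $k\ge3$, and let $w_1,\dots,w_k$ be waves of size at most $1$. Let $L$ be a form with $\|L\|\le1$, whose output has Fourier support in the set $3B$ of a sector $\theta$. Arrange the frequencies of $\theta,w_1,\dots,w_k$ as $\nu_1\ge\dots\ge\nu_{k+1}$. Then $L(w_1,\dots,w_k)=0$ unless $\nu_2\gtrsim\nu_1/k$, and
\[
\cN_\theta\big(L(w_1,\dots,w_k)\big)\le C^k\,\nu_1^{1-\kappa}\,\nu_3^{s_*-1}\prod_{i\ge4}\nu_i^{s_*}.
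\]
\end{lemma}

\begin{proof}
The first claim holds because the input frequencies add up to the output frequency. For the second, it suffices to estimate a product of translates of the $k+1$ functions, including the test function. The latter enters through a single $L^2$, $L^4$ or $L^\infty$ norm. We may therefore treat it as one wave, and then sum in $\ell^2$ over the intervals $I_m$. The factors with $i\ge5$ are bounded in $L^\infty$ by $C\nu_i^{n/2}$. For the other four there are three cases.

\emph{A. $\nu_3\le c_0\nu_2$.} We pair the first factor with the third, and the second with the fourth. By \eqref{sep} and Lemma~\ref{l:bi}, we obtain the bound $(\nu_1\nu_2)^{\frac{1-\kappa}2}(\nu_3\nu_4)^{\frac{n-1}2}$. This suffices, as $s_*-1\ge\frac{n-1}2$.

\emph{B. $\nu_3>c_0\nu_2$ and $\nu_4>c_2\nu_2/k$.} The four frequencies are comparable up to powers of $k$. Four $L^4$ bounds give $C^k\nu_1^{4\gamma+1}$, and $4\gamma+1\le2s_*-\kappa$.

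\emph{C. $\nu_3>c_0\nu_2$ and $\nu_4\le c_2\nu_2/k$.} We take $c_2\le c_0^2$, so that $\nu_4\le c_0\nu_3$. The frequency relation shows that $\nu_1\le C\nu_2$, and that the centers of the three highest sectors satisfy
\[
\pm\xi^1\pm\xi^2\pm\xi^3=O((\eta+c_2)\nu_1),
\]
with absolute constants.

Suppose (H4) holds. If $\eta$ and $c_2$ are small in terms of $c_0$, then two of these sectors have velocities which differ by at least $c\nu_1^{\kappa-1}$, with $c$ absolute. For small $\eta$, Lemma~\ref{l:bi} applies to this pair. It also applies to the remaining pair, by \eqref{sep}. The result is $\nu_1^{1-\kappa}(\nu_3\nu_4)^{\frac{n-1}2}$.

Without (H4), we place two high factors in $L^4$. This gives $\nu_1^{2\gamma+\frac12+\frac{1-\kappa}2}\nu_4^{\frac{n-1}2}$, and now $2\gamma+\frac12+\frac{1-\kappa}2=s_*-\kappa$.
\end{proof}

\begin{proposition}\label{p:src}
Let $f$ be a series of forms as in \eqref{rem}, with values in $\cH_\theta$, where $\theta$ has frequency $\lambda$. Assume that an input at frequency $\mu$ is a sum of waves, one in each sector at that frequency. In each term, one distinguished input has waves of size at most $d_\mu$, and the other inputs have waves of size at most $\eps_1\mu^{-s}$. Then
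\[
\cN_\theta(f)\lesssim\eps_1^2d_\lambda
\]
in each of the following cases:
\begin{enumerate}[label=(\roman*)]
\item $d$ is a $\sigma$-envelope, and the distinguished input has the highest frequency;
\item $d$ is a $\delta$-envelope.
\end{enumerate}
In case (ii), it suffices that $\|L\|\le C^k\lambda_{(1)}^{\kappa+\delta}$ for the terms where the distinguished input does not have the highest frequency.
\end{proposition}

\begin{proof}
We apply to each term a smooth multiplier equal to $1$ on $2B$ and supported in $3B$. Let $\lambda'$ be the distinguished frequency, and let $\mu_1\ge\dots\ge\mu_{k-1}$ be the other input frequencies. We claim that
\begin{equation}\label{claim}
\|L\|\,\nu_1^{1-\kappa}\nu_3^{s_*-1}\prod_{i\ge4}\nu_i^{s_*}\le C^k\mu_1^\delta\prod_i\mu_i^{s_*}.
\end{equation}
If $\mu_1<\min\{\lambda,\lambda'\}$, then $\nu_{i+2}=\mu_i$ and $\|L\|\le C^k\nu_1^{\kappa-1}\mu_1^{1+\delta}$, which gives \eqref{claim}. Otherwise $\mu_1\ge\nu_2\gtrsim\nu_1/k$. In that case we use $\|L\|\le C^k\nu_1^{\kappa+\delta}$, $\nu_3\le\nu_1$ and $\nu_{i+2}\le\mu_i$.

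By Lemma~\ref{l:multi}, the term contributes at most $C^kd_{\lambda'}\prod_i(\eps_1\mu_i^{-3\delta})$. If $\lambda'/\lambda\in[\frac1{32},32]$, then $d_{\lambda'}\lesssim d_\lambda$. If not, the frequency relation forces $\mu_1\gtrsim\max\{\lambda,\lambda'\}/k$, and therefore
\[
d_{\lambda'}\mu_1^{-2\delta}\lesssim C^k\max\{\lambda,\lambda'\}^{-\delta}d_\lambda .
\]
In case (i) with $\lambda'<\lambda$, we have used here that $\lambda'\ge\mu_1\gtrsim\lambda/k$. All frequency sums now converge, and $\sum_{k\ge3}C^k\eps_1^{k-1}\lesssim\eps_1^2$.
\end{proof}

\section{Low regularity Strichartz bounds for the paradifferential flow}\label{s:str}

Throughout this section we assume \eqref{boot1} and \eqref{boot2}, and fix $\theta$. The operator $\omega_j(D)+H_\theta(t)$ is bounded and self-adjoint on $\cH_\theta$, so it generates a unitary evolution $S(t,t')$.

\begin{theorem}\label{t:lin}
Let $w$ solve \eqref{lin} with $H=H_\theta$, and with $w(0)$ and $f$ taking values in $\cH_\theta$. Then
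\[
\sz w\lesssim\|w(0)\|_{L^2}+\cN_\theta(f).
\]
\end{theorem}

The main point is the homogeneous estimate
\begin{equation}\label{hom}
\|S(t,0)w_0\|_{L^4_{t,x}}\lesssim\lambda^{\gamma+\frac14}\|w_0\|_{L^2}.
\end{equation}
If $c_1\lambda<1$, this follows from (H2). So we assume $c_1\lambda\ge1$, and set $V=V_\theta$ and $e=V/|V|$. A function of $z$ is identified with a function of $x$ through $z=x\cdot e$.

\subsection{The escape function}

\begin{lemma}\label{l:W}
There is a function $W(t,z)\ge0$ such that:
\begin{enumerate}[label=(\roman*)]
\item $|\tilde U_\lambda|^2\lesssim W$, and $\|W\|_{L^\infty}+\|W\|_{L^\infty_tL^1_z}\lesssim\eps_1^2$;
\item $W(t,z)\le C\la\eta\lambda(z-z')\ra^2W(t,z')$, with $C$ absolute;
\item $\partial_tW+\partial_z\mathcal J=\Sigma$, where $|\mathcal J|\le\frac14|V|W$ and $\|\Sigma\|_{L^1_{t,z}}\lesssim\eps_1^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each term of \eqref{tU}, bound all inputs but the first in $L^\infty$ using \eqref{boot2}. This gives positive measures $\pi_\mu$ of mass $O(1)$, independent of $t$, such that
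\[
|\tilde U_\lambda(x)|\le\sum_{\theta'}\int|v_{\theta'}(x-y)|\,d\pi_\mu(y).
\]
The sum is over the sectors $\theta'$ at frequencies $\mu\le c_1\lambda$. Let $\rho_{\theta'}$ be the marginal density of $v_{\theta'}$, and let $\phi_\mu(z)=\mu\la\mu z\ra^{-1-\alpha}$. By frequency localization, $|v_{\theta'}|^2\lesssim\mu^{n-1}\phi_\mu*\rho_{\theta'}$. We define
\[
W(t,z)=\sum_{\theta'}\mu^{n-1+\delta}\int(\phi_\mu*\rho_{\theta'})(t,z-y\cdot e)\,d\pi_\mu(y).
\]
Then (i) follows from Cauchy--Schwarz, \eqref{boot2} and $2s>n+1$. Property (ii) holds for each $\phi_\mu$, since $\mu\le\eta\lambda$.

For (iii), we superpose the identities \eqref{df} for the $v_{\theta'}$. Since $\phi_\mu*k_{\theta'}\le C_\eta\phi_\mu$, we get $|\mathcal J|\le C_\eta(c_1\lambda)^{\kappa-1}W$. We now choose $c_1$ small in terms of $\eta$.
\end{proof}

Define
\[
q(t,z)=\lambda\int_{-\infty}^zW(t,z')\,dz',\qquad\beta(t)=\|\Sigma(t)\|_{L^1_z}.
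\]
For small $\eps_1$,
\begin{equation}\label{q}
0\le q\lesssim\lambda,\qquad\partial_zq=\lambda W\le\eta\lambda,\qquad|\partial_tq|\le\tfrac14|V|\lambda W+\lambda\beta(t).
\end{equation}
We split $[0,T]$ into $O(\lambda)$ intervals $I$ with $\lambda\int_I\beta\le1$. The slabs are described by the weights
\[
\chi_m=\la q-m\ra^{-2},\qquad m\in\mathbb Z.
\]
They satisfy $\sum_m\chi_m\approx\sum_m\chi_m^4\approx1$. By \eqref{q}, they also satisfy Lemma~\ref{l:W}(ii).

\begin{lemma}\label{l:slab}
Let $w$ be as in Lemma~\ref{l:flux}, with $f=0$ and $\|w(0)\|_{L^2}=1$. Then, for all $I$ and $m$,
\begin{equation}\label{slab}
\lambda^\kappa\int_I\!\int\chi_mW|w|^2\,dx\,dt\lesssim1,\qquad\quad\lambda^\kappa\int_0^T\!\!\int W|w|^2\,dx\,dt\lesssim\lambda .
\end{equation}
\end{lemma}

\begin{proof}
Let $\Phi$ be a bounded primitive of $\la\cdot\ra^{-2}$. By \eqref{df}, with $\varsigma=0$, and by \eqref{q},
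\begin{align*}
\frac d{dt}\int\Phi(q-m)\rho\,dz&=\int\chi_m\big(\partial_tq\,\rho+\lambda W(|V|\rho+r)\big)dz\\
&\ge\lambda\int\chi_mW\big(\tfrac34|V|\rho-A_\theta k_\theta*\rho\big)dz-\lambda\beta(t).
\end{align*}
Since $\chi_m$ and $W$ are slowly varying, $\int\chi_mW\,k_\theta*\rho\le C\int\chi_mW\rho$ with $C$ absolute. For small $\eta$ we have $CA_\theta\le\frac14|V|$. Integrating over $I$ gives the first bound. The second follows in the same way, with $q$ in place of $\Phi(q-m)$ and $[0,T]$ in place of $I$.
\end{proof}

\subsection{The homogeneous estimate}
Let $w=S(t,0)w_0$ with $\|w_0\|_{L^2}=1$. Denote by $a_{I,m}$ the first integral in \eqref{slab}. The two bounds there give
\begin{equation}\label{asum}
\sum_{I,m}a_{I,m}^2\le\sup_{I,m}a_{I,m}\cdot\sum_{I,m}a_{I,m}\lesssim\lambda .
\end{equation}

Let $\tilde\omega$ be the right side of \eqref{aff}, regarded as a symbol on $\R^n$. Then
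\[
(i\partial_t-\tilde\omega(D))(\chi_mw)=\chi_mH_\theta w+i(\partial_t\chi_m+V\cdot\nabla\chi_m)w-[E_0(D),\chi_m]w=:F_m .
\]
By \eqref{q} and slow variation,
\begin{equation}\label{chidiff}
|\chi_m(x)-\chi_m(x')|\lesssim\chi_m(x)W(x)\la\eta\lambda(x-x')\ra^5 .
\end{equation}
Also, \eqref{Hker} and Lemma~\ref{l:W} give $|H_\theta(x,x')|\lesssim\lambda^\kappa W(x)\cK(x-x')$. Hence
\[
|F_m|\lesssim\lambda^\kappa\chi_mW\,(\cK*|w|)+\lambda\beta\chi_m|w| .
\]
Using slow variation once more, on $I$ we can write
\[
F_m=(\lambda^\kappa\chi_mW)^{\frac12}g+g',\qquad\|g\|_{L^2(I\times\R^n)}^2\lesssim a_{I,m},\qquad|g'|\lesssim\lambda\beta\chi_m|w| .
\]

Let $P$ be the product of $\Pi_j(D)$ with a smooth real multiplier equal to $1$ on $2B$ and supported in $3B$. Then $Pw=w$ and $P\tilde\omega(D)=\omega(D)P$. The first bound in \eqref{slab}, for $H=0$, shows by duality that the map
\[
g\mapsto\int_Ie^{it\omega(D)}P(\lambda^\kappa\chi_mW)^{\frac12}g\,dt
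\]
is bounded from $L^2_{t,x}$ to $L^2_x$, uniformly in $I$ and $m$. Let $t_I$ be the left endpoint of $I$. By (H2), Duhamel's formula and Lemma~\ref{l:ck},
\[
\lambda^{-\gamma}\|P(\chi_mw)\|_{L^4(I\times\R^n)}\lesssim\|\chi_mw(t_I)\|_{L^2}+a_{I,m}^{\frac12}+\int_I\lambda\beta\,\|\chi_mw\|_{L^2}\,dt .
\]
For fixed $I$, the first and third terms have $\ell^4_m$ norm $O(1)$. There are $O(\lambda)$ intervals, so by \eqref{asum}
\[
\sum_m\|P(\chi_mw)\|_{L^4([0,T]\times\R^n)}^4\lesssim\lambda^{4\gamma+1}.
\]

Finally, $\chi_mw=P(\chi_mw)-[P,\chi_m]w$. By \eqref{chidiff}, $|[P,\chi_m]w|\lesssim\eps_1^2\chi_m\,\cK*|w|$. Since $\sum_m\chi_m^4\approx1$, we obtain
\[
\|w\|_{L^4}\lesssim\lambda^{\gamma+\frac14}+\eps_1^2\|w\|_{L^4}.
\]
The norm is finite by Bernstein's inequality, so \eqref{hom} follows.

\subsection{Proof of Theorem~\ref{t:lin}}
By \eqref{hom} and Lemma~\ref{l:flux}, each $S(t,0)w_0$ is a $\theta$-wave of size $\lesssim\|w_0\|_{L^2}$. Write $w(t)=S(t,0)y(t)$. Consider a partition of $[0,T]$ into intervals $I_m$, and let $y_m$ be the increment of $y$ on $I_m$. Then
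\[
\sum_m\|y_m\|_{L^2}^2\le\iint|f|\,\Big|\sum_m1_{I_m}S(t,0)y_m\Big|\lesssim\cN_\theta(f)\Big(\sum_m\|y_m\|_{L^2}^2\Big)^{\frac12}.
\]
Thus the supremum and the $2$-variation of $y$ are bounded by some $Y\lesssim\|w(0)\|_{L^2}+\cN_\theta(f)$.

We recall the argument for the embedding $V^2\subset U^4$, see \cite{HHK}. Let $y^{i}$ be the step function which is reset to the current value of $y$ each time the two differ by $2^{-i}Y$. Then $y^{i+1}-y^i$ has $O(4^i)$ steps, with values of size $O(2^{-i}Y)$. By \eqref{hom}, it contributes $O(\lambda^{\gamma+\frac14}2^{-i/2}Y)$ to the $L^4$ norm of $w$. Summing over $i$ gives $\|w\|_{L^4}\lesssim\lambda^{\gamma+\frac14}Y$.

Lastly, $w$ is itself a wave, so $\iint|f||w|\le\cN_\theta(f)\sz w$. Hence $\sz w\lesssim Y+(\cN_\theta(f)\sz w)^{1/2}$, and the theorem follows. \qed

\section{The global well-posedness result}\label{s:gwp}

\subsection{A-priori bounds: proof of Theorem~\ref{t:fe}(a)}
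For a $\sigma$-envelope $d$ for $u_0$, let
\[
X_d(T)=\sup_\theta d_\lambda^{-1}\sz{v_\theta}+\sup_\lambda d_\lambda^{-1}\|u_\lambda\|_{L^\infty_tL^2_x},
\]
with all norms taken on $[0,T]$. The assumed regularity of $u$, the equation and Bernstein's inequality bound both norms by $C(u,T)\lambda^{-\sigma-\frac12}$. Since $d_\lambda\ge d_1\lambda^{-\sigma}$, the quantity $X_d$ is finite and continuous in $T$. By \eqref{uv}, $X_d(0)\lesssim1$.

Assume \eqref{boot1} and \eqref{boot2}. Propositions~\ref{p:para} and \ref{p:src}(i) give $\cN_\theta(f_\theta)\lesssim\eps_1^2X_dd_\lambda$. By Theorem~\ref{t:lin} and \eqref{uv},
\[
X_d\lesssim1+\eps_1^2X_d,\qquad\text{hence}\qquad X_d\lesssim1 .
\]
Take first $d_\lambda=C\eps\lambda^{-s}$. If $C_1$ is large and $\eps$ is small, this improves \eqref{boot1} and \eqref{boot2}, which therefore hold on all of $[0,T]$. So $X_d\lesssim1$ for every $d$. The $L^4$ bound for $u_\lambda$ follows from that for $v_\lambda$ and from \eqref{uv}.

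\subsection{Difference bounds: proof of Theorem~\ref{t:fe}(b)}
Let $d$ be the minimal $\delta$-envelope for $u_0-u_0'$, or any positive $\delta$-envelope if the data coincide. The difference $z_\theta=v_\theta-v_\theta'$ solves
\[
i\partial_tz_\theta=(\omega_j(D)+H_\theta)z_\theta+g_\theta,\qquad g_\theta=(H_\theta-H'_\theta)v'_\theta+f_\theta-f'_\theta .
\]
The quantity $X=\sup_\theta\sz{z_\theta}/d_\lambda$ is finite, as above. After telescoping, each term of $g_\theta$ has exactly one input which is a difference. In $(H_\theta-H'_\theta)v'_\theta$ this input is not the highest, and the forms have norm at most $C^k\lambda^\kappa$. So Proposition~\ref{p:src}(ii) gives $\cN_\theta(g_\theta)\lesssim\eps_1^2Xd_\lambda$.

At a fixed time, the $L^2$ norm of $(v_\lambda-v'_\lambda)-(u_\lambda-u'_\lambda)$ is bounded by a constant times
\[
\eps_1^2\sum_{\lambda'\approx\lambda}\|u_{\lambda'}-u'_{\lambda'}\|_{L^2}+\eps_1^2\lambda^{-s}\sum_{\mu\le\lambda}\mu^{\frac n2}\|u_\mu-u'_\mu\|_{L^2},
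\]
and the same holds sector by sector. Since $s>\frac n2+\delta$, envelope bounds pass from $u-u'$ to $z$, and back. In particular $\|z_\theta(0)\|_{L^2}\lesssim d_\lambda$, and Theorem~\ref{t:lin} gives $X\lesssim1+\eps_1^2X$. Thus $\|u_\lambda-u'_\lambda\|_{L^\infty_tL^2_x}\lesssim d_\lambda$, and we sum in $\ell^2$. \qed

\medskip
We now prove Theorem~\ref{t:gen}. The hypotheses are invariant under translation and reversal of time. So Theorem~\ref{t:fe} applies with data at any time, and in both directions.

\subsection{Existence of regular solutions}
For large dyadic $\Lambda$, let
\[
\ell^\Lambda=I+\psi(\xi/\Lambda)(\ell-I),\qquad h^\Lambda=\psi(\xi/\Lambda)h,\qquad b^\Lambda=(\ell^\Lambda)^{-1}(\omega+h^\Lambda)\ell^\Lambda-\omega .
\]
Let $R^\Lambda$ consist of the terms of $R$ whose input frequencies are all at most $\Lambda$. We may assume that each form in $iR$ is real. The resulting nonlinearities $N^\Lambda$ satisfy Definition~\ref{d:N} and (H3) uniformly in $\Lambda$. Each $N^\Lambda$ is a Lipschitz map from a small ball of $H^s$ into every Sobolev space.

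Let $u_0\in H^\infty$ be small in $H^s$. By the contraction principle, the truncated equation has a local $H^\infty$ solution $u^\Lambda$, which continues as long as it stays small in $H^s$. We apply Theorem~\ref{t:fe}(a) with $\sigma=\sigma_0+\kappa+2$. It shows that $u^\Lambda$ is global, small in $H^s$, and bounded in $L^\infty_tH^{\sigma-1/2}$ uniformly in $\Lambda$. Then $\partial_tu^\Lambda$ is bounded in $L^\infty_tL^2$, and $(N-N^\Lambda)(u^\Lambda)\to0$ in $L^\infty_tL^2$.

A subsequence converges locally uniformly to some $u$. Each form passes to the limit by dominated convergence, and the series converge uniformly. So $u$ solves \eqref{qd}. It is Lipschitz in time in $L^2$ and bounded in $H^{\sigma-1/2}$, hence it is regular. Uniqueness follows from Theorem~\ref{t:fe}(b).

\subsection{Rough solutions as limits of smooth solutions}
From now on $\sigma=\sigma_0$. Consider a sequence of small $H^\infty$ data converging in $H^s$. By Theorem~\ref{t:fe}(b), the solutions form a Cauchy sequence in $C_b(\R;L^2)$. By \eqref{fe}, their high frequency tails are uniformly small in $L^\infty_tH^s$. So they converge in $C_b(\R;H^s)$. The bounds in Theorem~\ref{t:fe} pass to the limit, and the same argument then gives continuous dependence. This proves part (a).

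\subsection{Scattering and completeness}
Let $u$ be the solution with small $H^\infty$ data $\varphi$ at some initial time. For an interval $J$, set $Z(J)=\sum_\lambda\|u_\lambda\|_{L^4(J\times\R^n)}$. In each term of $N(u)$, we place the three highest inputs in $L^4$ and the others in $L^\infty$. With \eqref{fe}, this gives
\begin{equation}\label{tame}
\sum_\lambda\lambda^{2|\gamma|}\|P_\lambda N(u)\|_{L^{4/3}(J\times\R^n)}\lesssim Z(J)^2\sum_\lambda\lambda^{\kappa+2|\gamma|+2}\|u_\lambda\|_{L^4}\le C_\varphi Z(J)^2 .
\end{equation}
Here $C_\varphi$ depends only on $\|\varphi\|_{H^\sigma}$, and $Z(\R)<\infty$. By the dual form of (H2), $e^{it\omega(D)}u(t)$ converges in $L^2$ as $t\to\pm\infty$. By \eqref{fe}, it converges in $H^s$. Rough solutions are limits of such solutions in $C_b(\R;H^s)$. So they scatter too, and $u_\pm$ depend continuously on $u_0$. This proves (b).

For (c), it suffices to consider $u_+$. We apply Theorem~\ref{t:fe} with data at time $0$, and then with data at a time $t\to\infty$. After shrinking $\mathcal B$, this gives
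\begin{equation}\label{back}
\|u_0-u_0'\|_{L^2}\approx\|u_+-u'_+\|_{L^2},\qquad\|P_\lambda u_0\|_{L^2}\lesssim d_\lambda[u_+].
\end{equation}
So the map $u_0\mapsto u_+$ is bi-Lipschitz in $L^2$, and its inverse is continuous in $H^s$.

It remains to prove surjectivity near $0$. Let $\varphi\in H^\infty$ be small in $H^s$, and let $u^T$ be the solution with $u^T(T)=e^{-iT\omega(D)}\varphi$. Set
\[
o_T=\sum_\lambda\|e^{-it\omega(D)}\varphi_\lambda\|_{L^4([T,\infty)\times\R^n)},
\]
which tends to $0$ as $T\to\infty$. By (H2), Lemma~\ref{l:ck} and \eqref{tame}, the solution $u^T$ satisfies
\[
Z([T,T'])\le o_T+C_\varphi Z([T,T'])^2 .
\]
For large $T$, continuity in $T'$ gives $Z([T,\infty))\le2o_T$. By \eqref{tame} again, $u^T_+\to\varphi$ in $L^2$. Then \eqref{back} shows that $u^T(0)$ converges in $L^2$, and \eqref{fe} shows that it converges in $H^s$. The limit has scattering state $\varphi$. A general small $\varphi\in H^s$ is reached by approximation, using \eqref{back}. This completes the proof of Theorems~\ref{t:main} and~\ref{t:gen}. \qed

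\section{Ill-posedness at and below the threshold}\label{s:ill}

Here we prove Theorem~\ref{t:ill}. By (H1), along a sequence of dyadic $\lambda\to\infty$ we have $\lambda^{1-\kappa}\nabla\omega(\lambda e_1)\to V\ne0$. Fix a unit vector $\mathbf n\perp V$, and set
\[
a(u)=\Re u\;\partial_{\mathbf n}\Im u,\qquad N(u)=i\sum_{\lambda'}a(u_{\le\lambda'/32})\la D\ra^{\kappa-1}u_{\lambda'} .
\]
This is a remainder, so (H3) holds with $b=h=0$ and $\ell=I$. Since $s>\frac n2$, the map $N$ sends bounded subsets of $H^s$ to bounded subsets of $H^{s-\kappa}$. Suppose that, for some $\eps,T,K$, every Schwartz datum of size at most $\eps$ has a solution on $[0,T]$ bounded by $K$ in $H^s$.

\emph{The background.} Let $f$ be a real Schwartz function with compact Fourier support, with $f(0)\ne0$ and $\|f\|_{H^s}\le\eps/4$. Set $F(\tau)=f(\tau V)$. The distribution
\[
f'\mapsto\int F(\tau)\,\partial_{\mathbf n}f'(\tau V)\,d\tau
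\]
has squared $H^{-s}$ norm
\[
c\int|\hat F(V\cdot\xi)|^2|\mathbf n\cdot\xi|^2\la\xi\ra^{-2s}\,d\xi ,
\]
which is infinite because $2s-2\le n-1$. Hence, for any $\Gamma$, there are a Schwartz function $\varphi=f+if'$ with compact Fourier support, and $\tau_0>0$, such that
\[
\|\varphi\|_{H^s}\le\frac\eps2,\qquad\int_{-\tau_0}^{\tau_0}a(\varphi)(\tau V)\,d\tau>\Gamma .
\]
Take $\Gamma$ large, and choose $g\in C_c^\infty$ concentrated near $-\tau_0V$, with $\|g\|_{L^2}=\eps/4$. Then the solution of
\begin{equation}\label{transp}
\partial_\tau w+V\cdot\nabla w=a(\varphi)w,\qquad w(0)=g,
\end{equation}
satisfies $\|w(2\tau_0)\|_{L^2}>K$.

\emph{The high frequency limit.} For large $\lambda$ in our sequence, the datum $\varphi+\lambda^{-s}e^{i\lambda x_1}g$ has size at most $\eps$. Let $u$ be a corresponding solution bounded by $K$. For $0\le\tau\le2\tau_0$, set
\[
t=\lambda^{1-\kappa}\tau,\qquad w^\lambda(\tau)=\lambda^se^{-i\lambda x_1+it\omega(\lambda e_1)}\tilde P_\lambda u(t).
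\]
These functions are bounded in $L^\infty_\tau L^2$, and $w^\lambda(0)\to g$. On each fixed frequency ball their $L^2$ norm is at most $K+o(1)$.

Since $\partial_tu$ is bounded in $H^{s-\kappa}$ and $t\to0$, interpolation gives $u(t)\to\varphi$ in $H^{s'}$ for all $s'<s$, uniformly in $\tau$. Taking $s'>\frac n2\ge1$, we get $a(u_{\le\lambda'/32})\to a(\varphi)$ in $L^2$ for $\lambda'\approx\lambda$.

Now test the equation for $w^\lambda$ against a function $\zeta$ with $\hat\zeta\in C_c^\infty$. Only the terms of $N$ with $\lambda'\in\{\lambda/2,\lambda,2\lambda\}$ contribute. In these we can replace $a(u_{\le\lambda'/32})$ by $a(\varphi)$, with an error $o(1)\|\zeta\|_{L^\infty}$. As $a(\varphi)$ has compact Fourier support, we arrive at
\[
\frac d{d\tau}\la w^\lambda,\zeta\ra=\Big\la-i\lambda^{1-\kappa}\big(\omega(D+\lambda e_1)-\omega(\lambda e_1)\big)w^\lambda+a(\varphi)\lambda^{1-\kappa}\la D+\lambda e_1\ra^{\kappa-1}w^\lambda,\ \zeta\Big\ra+o(1).
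\]
The two multipliers converge, locally uniformly in frequency, to $-V\cdot\nabla$ and to $1$. By the Arzel\`a--Ascoli theorem, a subsequence of $w^\lambda$ converges weakly, for each $\tau$, to a solution of \eqref{transp}. This limit has $L^2$ norm at most $K$ at $\tau=2\tau_0$. By uniqueness for \eqref{transp}, this is a contradiction. \qed

\end{document}
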